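# An unconditional proof of Serre's cyclicity conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve over a number field $K$. We prove that the primes at which the reduction of $E$ has a cyclic group of points have natural density $\sum_m\mu(m)/[K(E[m]):K]$. Serre proved this over $\mathbb Q$ under the generalized Riemann hypothesis, and it had remained open for curves without complex multiplication. The new ingredient is the bound $O_E\bigl(x\log m/(m^2\log x)\bigr)$, valid for all $m\ge2$ and $x\ge2$, for the number of primes of norm at most $x$ modulo which $E$ has $m^2$ rational $m$-torsion points. Its proof uses a Hankel determinant and no $L$-functions. The bound extends to abelian varieties.

## 1. Introduction

### 1.1. The problem

Silverman and Stange [SS] study pairs of primes $(p,q)$ with $\#E(\mathbb F_p)=q$ and $\#E(\mathbb F_q)=p$. Their predictions rest on Koblitz's conjecture [Kob] on how often $E(\mathbb F_p)$ has prime order. That conjecture, like the Lang–Trotter conjecture on primitive points [LT], imposes a condition on Frobenius for every prime $\ell$ and asserts that inclusion–exclusion over all $\ell$ gives the right answer. The basic obstacle is the contribution of large $\ell$.

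A group that has prime order, or is generated by a given point, is cyclic. So the first question of this kind is how often $E(\mathbb F_p)$ is cyclic. We settle this question. The conjectures of Koblitz, Lang–Trotter and Silverman–Stange remain open.

Let $E$ be an elliptic curve over a number field $K$. Throughout, $\mathfrak p$ denotes a prime of good reduction, $k_{\mathfrak p}$ its residue field, and $N\mathfrak p=\#k_{\mathfrak p}$. Write
$$E(k_{\mathfrak p})\cong\mathbb Z/d_{\mathfrak p}\times\mathbb Z/e_{\mathfrak p},\qquad d_{\mathfrak p}\mid e_{\mathfrak p}.$$
Put $K_m=K(E[m])$ and $n_m=[K_m:K]$, and define
$$C_E(x)=\#\{\mathfrak p: N\mathfrak p\le x,\ E(k_{\mathfrak p})\text{ is cyclic}\},\qquad \delta_E=\sum_{m\ge1}\frac{\mu(m)}{n_m}.$$
The *cyclicity conjecture* states that $C_E(x)=(\delta_E+o(1))\operatorname{Li}(x)$.

### 1.2. Previous results

The question goes back to Borosh, Moreno and Porta [BMP]. For $K=\mathbb Q$ the main results were the following.

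- Serre [Se1] proved the conjecture under the generalized Riemann hypothesis (GRH). Under GRH, Cojocaru and Murty [CM] obtained the error term $O_E(x^{5/6}(\log x)^{2/3})$ for curves without complex multiplication (CM).
- M. R. Murty [Mu] proved it unconditionally for CM curves.
- Gupta and Murty [GM] proved unconditionally that $C_E(x)\gg_E x/(\log x)^2$ whenever $\mathbb Q(E[2])\ne\mathbb Q$.
- Cojocaru [Co] replaced GRH by the hypothesis that the Dedekind zeta functions of the $K_m$ have no zeros in $\operatorname{Re}s>3/4$.
- Banks and Shparlinski [BS] proved the conjecture on average over $E$.

Campagna and Stevenhagen [CS] treated general $K$ under GRH. See [JSV] for a recent account.

Following [OA], recent preprints give zero-free half-planes for all Dedekind zeta functions: $\operatorname{Re}s>31/32$ in [CT] and $\operatorname{Re}s>0.87488\ldots$ in [Li]. These do not reach the $3/4$ required in [Co]. None of our theorems depends on them.

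The difficulty is to bound
$$\pi_E(x;m)=\#\{\mathfrak p:N\mathfrak p\le x,\ m\mid d_{\mathfrak p}\}$$
when $m$ is a small power of $x$. Over $\mathbb Q$, the Brun–Titchmarsh inequality gives about $x/(\varphi(m)\log x)$, and counting traces of Frobenius gives $O(x^{3/2}/m^3)$. Neither is strong enough to sum over that range.

### 1.3. New results

**Theorem 1.** *For every elliptic curve $E$ over every number field $K$,*
$$C_E(x)=(\delta_E+o(1))\operatorname{Li}(x)\qquad(x\to\infty).$$
*In particular, if $K=\mathbb Q$ and $\mathbb Q(E[2])\neq\mathbb Q$, then $E(\mathbb F_p)$ is cyclic for a positive proportion of primes $p$.*

Theorem 1 follows from a uniform estimate of Chebyshev type. Put
$$\theta_E(x;m)=\sum_{N\mathfrak p\le x,\ m\mid d_{\mathfrak p}}\log N\mathfrak p .$$

**Theorem 2.** *Let $E$ be given by $Y^2=X^3+aX+b$ with $a,b\in\mathcal O_K$, and put $H=\prod_{\sigma:K\to\mathbb C}\max(1,|\sigma a|,|\sigma b|)$. For all integers $m\ge2$ and all $x>0$,*
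$$\theta_E(x;m)\ll\frac{x}{m^2}\bigl([K:\mathbb Q]\log m+\log H\bigr),$$
*with an absolute implied constant.*

The exponent $2$ cannot be increased. Indeed, a CM curve has $n_m\le 2m^2$, and $\theta_E(x;m)\sim x/n_m$ for fixed $m$.

**Theorem 3.** *Let $E$ be an elliptic curve over a number field $K$.*

**(a)** *Let $\Phi:\mathbb N\to\mathbb C$ satisfy $\Phi(n)=O(n^{1-\varepsilon})$ for some $\varepsilon>0$, and put $\Phi^*(m)=\sum_{jk=m}\mu(j)\Phi(k)$. Then*
$$\lim_{x\to\infty}\frac1{\operatorname{Li}(x)}\sum_{N\mathfrak p\le x}\Phi(d_{\mathfrak p})=\sum_{m\ge1}\frac{\Phi^*(m)}{n_m}.$$

**(b)** *If $\psi(t)\to\infty$, then $e_{\mathfrak p}\ge N\mathfrak p/\psi(N\mathfrak p)$ for a set of primes of density one.*

**(c)** *There is a constant $c_E>0$ such that $\sum_{N\mathfrak p\le x}e_{\mathfrak p}\sim c_E\operatorname{Li}(x^2)$.*

**(d)** *We have $\sum_{N\mathfrak p\le x}d_{\mathfrak p}\ll_E x\log x$.*

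**(e)** *Let $1/2\le\Theta<1$. If no $\zeta_{K_m}(s)$ vanishes in $\operatorname{Re}s>\Theta$, then*
$$C_E(x)=\delta_E\operatorname{Li}(x)+O_{E,\Theta}\bigl(x^{(1+\Theta)/2}(\log x)^{1/2}\bigr).$$

For non-CM curves over $\mathbb Q$, statements of type (a) [AG, FM], (b) [Du] and (c) [FK] were previously known only conditionally.

Part (d) concerns a problem of Kowalski [Kow]. For CM curves over $\mathbb Q$ the sum has order $x$ [FP], so as a bound for all curves, (d) is within a factor $\log x$ of optimal.

Under GRH, part (e) lowers the exponent $5/6$ of [CM] to $3/4$. Combined with the preprint [Li], which permits $\Theta=7/8$, it gives the error term $O_E(x^{15/16}(\log x)^{1/2})$ with no hypothesis.

Now let $A/K$ be an abelian variety of dimension $g\ge1$. Let $d_{\mathfrak p}$ be the largest $m$ such that $A(k_{\mathfrak p})$ contains $(\mathbb Z/m)^{2g}$, and define $K_m$, $n_m$ and $\theta_A(x;m)$ as before.

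**Theorem 4.** *For all $m\ge2$ and $x>0$ we have $\theta_A(x;m)\ll_A x\,m^{-2}\log m$. Theorem 3(a) holds for $A$. In particular, the primes for which $A(k_{\mathfrak p})$ can be generated by $2g-1$ elements have density $\sum_m\mu(m)/n_m$.*

For general $A$, such densities were previously obtained under GRH; see [AG, HT].

### 1.4. The method

Division by $m$ in the formal group of $E$ defines a power series $f$. If $m\mid d_p$, then $(1-\mathrm{Fr})/m$ is an endomorphism of $E$ modulo $p$, of degree about $p/m^2$. Since the Frobenius $\mathrm{Fr}$ vanishes to order $p$ at the origin, this endomorphism agrees with division by $m$ to order $p$. So modulo $p$, the series $f$ has an exceptionally good rational approximation. In characteristic zero, a differential equation forbids such approximations. Hence a certain nonzero Hankel minor is divisible by a high power of every such $p$, and the size of the minor limits the number of these primes.

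Several ingredients have classical antecedents.

- The analogous argument for $(1+w)^{1/m}$ is close to Erdős's version [Er] of Chebyshev's method for arithmetic progressions. It saves a factor $m$, where ours saves the summable factor $m^2$.
- Mahler [Ma] observed that Frobenius produces very good approximations in characteristic $p$.
- Our zero estimates use the idea of Kolchin [Kol].
- Padé approximation and interpolation were applied to formal groups by D. and G. Chudnovsky [CC] and by Bost [Bo], to prove isogeny and algebraicity theorems.

## 2. Preliminaries

We use the following standard facts for elliptic curves [Si] and for abelian varieties [Mum]. Let $q=N\mathfrak p$, and let $\mathrm{Fr}$ be the $q$-power Frobenius endomorphism of the reduction.

**(F1)** We have $m\mid d_{\mathfrak p}$ if and only if $\mathfrak p\nmid m$ and $\mathfrak p$ splits completely in $K_m$.

**(F2)** By the Hasse–Weil bound, $d_{\mathfrak p}\le\sqrt q+1\le2\sqrt q$.

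**(F3)** If $m\mid d_{\mathfrak p}$, then $1-\mathrm{Fr}=m\beta$ for an endomorphism $\beta$ of the reduction. This holds because $[m]$ is separable and $1-\mathrm{Fr}$ kills its kernel.

**Lemma 5.** *Let $\mathbf B$ be a matrix over $\mathcal O_K$ with $\nu$ rows and of rank $\nu$. Suppose that for each embedding $\sigma:K\to\mathbb C$, the entries of $\sigma\mathbf B$ have absolute value at most $B_\sigma$. Let $\eta>0$, and let $\mathcal P$ be a set of primes modulo each of which $\mathbf B$ has rank at most $(1-\eta)\nu$. Then*
$$\eta\sum_{\mathfrak p\in\mathcal P}\log N\mathfrak p\le\sum_\sigma\log(\nu B_\sigma).$$

*Proof.* Choose a $\nu\times\nu$ submatrix with determinant $D\ne0$. For $\mathfrak p\in\mathcal P$, its Smith normal form over the local ring at $\mathfrak p$ has at least $\eta\nu$ diagonal entries in $\mathfrak p$. So $\operatorname{ord}_{\mathfrak p}D\ge\eta\nu$. Therefore
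$$\prod_{\mathfrak p\in\mathcal P}(N\mathfrak p)^{\eta\nu}\le|N_{K/\mathbb Q}D|\le\prod_\sigma(\nu B_\sigma)^\nu.\qquad\square$$

## 3. Proof of Theorem 2

Fix $m\ge2$. Put
$$w=1/X,\qquad G(w)=w+aw^3+bw^4,\qquad h_\sigma=\max(1,|\sigma a|,|\sigma b|),$$
and let $\Delta=-16(4a^3+27b^2)$.

### 3.1. The division series

We have $X\circ[m]=P_m(X)/Q_m(X)$ with $P_m,Q_m\in\mathbb Z[a,b][X]$. Here $P_m$ is monic of degree $m^2$, and $Q_m$ has degree $m^2-1$ and leading coefficient $m^2$ [Si, Exercise 3.7]. The formula also holds modulo every $\mathfrak p\nmid\Delta$. Thus $w\circ[m]=\lambda(w)$, where $\lambda$ is a rational function of degree $m^2$ whose expansion satisfies
$$\lambda(w)\in m^2w+w^2\mathcal O_K[[w]].$$
Let
$$f(w)=\sum_{k\ge1}c_kw^k=m^{-2}w+\cdots\in K[[w]]$$
be the compositional inverse of $\lambda$.

**Lemma 6.** *The series $f$ satisfies*
$$m^2G(w)\,f'(w)^2=G(f(w)).\tag{1}$$
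*Over any extension field of $K$, it is the only solution of the form $m^{-2}w+O(w^2)$.*

*Proof.* The invariant differential $\omega=dX/(2Y)$ satisfies $\omega^2=(dw)^2/(4G(w))$ and $[m]^*\omega=m\omega$. Hence $G(w)\lambda'(w)^2=m^2G(\lambda(w))$. Substituting $f(w)$ for $w$ and using $\lambda'(f)f'=1$ gives (1).

Suppose that $r=f+\epsilon w^k+\cdots$ is another solution, with $k\ge2$ and $\epsilon\ne0$. Then
$$m^2G(w)(r'^2-f'^2)=2k\epsilon w^k+\cdots,\qquad G(r)-G(f)=\epsilon w^k+\cdots.$$
So $(2k-1)\epsilon=0$, which is impossible in characteristic zero. $\square$

**Lemma 7.** *There is an absolute constant $C_0\ge1$ such that, for all $k\ge1$ and all $\sigma$,*
$$m^{4k}c_k\in\mathcal O_K\qquad\text{and}\qquad|\sigma c_k|\le(C_0h_\sigma)^k.$$

*Proof.* The series $\Lambda(u)=m^{-4}\lambda(m^2u)$ lies in $u+u^2\mathcal O_K[[u]]$, so its compositional inverse does too. Since $f(m^4u)=m^2\Lambda^{-1}(u)$, the first assertion follows.

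For the second, regard $K$ as a subfield of $\mathbb C$ through $\sigma$, and write $h=h_\sigma$. For $|w|\le1/(2h)$ define
$$S(w)=w\Bigl(\int_0^1(1+aw^2s^4+bw^3s^6)^{-1/2}\,ds\Bigr)^2=\Bigl(\int_0^w\frac{du}{2\sqrt{G(u)}}\Bigr)^2.$$
On this disc $|aw^2s^4+bw^3s^6|\le3/8$. So $S$ is holomorphic, $S(w)=w+\cdots$, and $|S(w)|\le2|w|$. Moreover $G(w)S'(w)^2=S(w)$.

Let $r(w)=S^{-1}(S(w)/m^2)$, defined near $0$. Differentiate $S(r)=S(w)/m^2$ and square. This gives
$$\frac{S(r)}{G(r)}\,r'^2=\frac{S(w)}{m^4G(w)}.$$
Thus $r$ satisfies (1), and $r=f$ by Lemma 6.

The function $T(u)=hS(u/h)=u+\cdots$ is bounded by $1$ on $|u|\le1/2$. By Cauchy's estimates, there is an absolute constant $\varrho\in(0,1/2)$ such that $|T'(u)-1|\le1/2$ for $|u|\le\varrho$. On that disc $T$ is injective and $|u|/2\le|T(u)|\le3|u|/2$. Its image therefore contains the open disc of radius $\varrho/2$. It follows that
$$hf(u/h)=T^{-1}(T(u)/m^2)$$
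is holomorphic and bounded by $1$ on $|u|<\varrho/3$. Cauchy's estimates give the assertion with $C_0=3/\varrho$. $\square$

### 3.2. No good approximations in characteristic zero

The essential feature of the next bound is that it does not depend on $m$.

**Lemma 8.** *Let $M\ge1$, and let $U,V\in K[w]$ have degree at most $M$, with $V\ne0$. Then*
$$\operatorname{ord}_{w=0}(Vf-U)\le4M.$$

*Proof.* Suppose that $U\equiv Vf\pmod{w^{4M+1}}$. Consider the polynomial
$$R=m^2G(w)(U'V-UV')^2-(UV^3+aU^3V+bU^4).$$
Since $\deg(U'V-UV')\le2M-2$, we have $\deg R\le4M$.

Our assumption gives $U'V-UV'\equiv V^2f'\pmod{w^{4M}}$. As $w$ divides $G(w)$, it follows from (1) that
$$R\equiv V^4\bigl(m^2G(w)f'^2-G(f)\bigr)=0\pmod{w^{4M+1}}.$$
Hence $R=0$, which says that $r=U/V$ satisfies (1).

Since $\operatorname{ord}V\le M$, we also have $r\equiv f\pmod{w^{3M+1}}$. So $r=f$ by Lemma 6. Then $\lambda(r(w))=w$ as rational functions, and comparing degrees gives $m^2\deg r=1$. This contradicts $m\ge2$. $\square$

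### 3.3. Good approximations modulo split primes

**Lemma 9.** *Suppose that $\mathfrak p\nmid\Delta$ and $m\mid d_{\mathfrak p}$, and put $q=N\mathfrak p$. There is a rational function $\rho\in k_{\mathfrak p}(w)$ with $\rho(0)=0$ such that*
$$\deg\rho=\frac{\#E(k_{\mathfrak p})}{m^2}\le\frac{4q}{m^2}\qquad\text{and}\qquad\bar f\equiv\rho\pmod{w^{(q+1)/2}}.$$

Here a bar denotes reduction modulo $\mathfrak p$. The reduction $\bar f$ exists by Lemma 7 and (F1), and $q$ is odd because $\mathfrak p\nmid\Delta$.

*Proof.* Write $1-\mathrm{Fr}=m\beta$ as in (F3). Then $\deg\beta=\#E(k_{\mathfrak p})/m^2$. Since $\beta$ commutes with $[-1]$, we have $w\circ\beta=\rho(w)$ for a rational function $\rho$ with $\deg\rho=\deg\beta$ and $\rho(0)=0$.

Let $t=-X/Y$ be the usual parameter at the origin, and let $\mathcal F$ be the formal group law. We have $t\circ\mathrm{Fr}=t^q$ and $t\circ[-1]=-t$. Hence
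$$t\circ(1-\mathrm{Fr})=\mathcal F(t,-t^q)\equiv t\pmod{t^q}.$$
Since $w=t^2+\cdots$ in $k_{\mathfrak p}[[t]]$, it follows that $w\circ(1-\mathrm{Fr})\equiv w\pmod{t^{q+1}}$.

But $w\circ(1-\mathrm{Fr})=w\circ[m]\circ\beta=\bar\lambda(\rho(w))$. Therefore
$$\bar\lambda(\rho(w))\equiv w\pmod{w^{(q+1)/2}}.$$
Applying $\bar f$ to both sides proves the lemma. $\square$

For example, take $Y^2=X^3-X$ and $m=2$. Then $f=w/4+3w^3/64+\cdots$. Modulo $5$ the curve has $8$ points, and $\rho=4w/(1-w^2)$ agrees with $\bar f=4w+2w^3+\cdots$ modulo $w^3$.

### 3.4. The determinant

Put $\mathcal L=[K:\mathbb Q]\log m+\log H$. For $2\le m\le11$, Theorem 2 follows from Chebyshev's bound $\sum_{N\mathfrak p\le x}\log N\mathfrak p\ll[K:\mathbb Q]\,x$. So let $m\ge12$, and put
$$\mathcal P=\{\mathfrak p\nmid\Delta:\ x/2<N\mathfrak p\le x,\ m\mid d_{\mathfrak p}\}.$$
We claim that
$$\sum_{\mathfrak p\in\mathcal P}\log N\mathfrak p\ll\frac{x}{m^2}\,\mathcal L.\tag{2}$$

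Let $n=\lfloor4x/m^2\rfloor$. If $n=0$, then $\mathcal P$ is empty by (F2). Otherwise put $M=2n-1$ and consider the matrix
$$\mathbf B=\bigl(m^{4k}c_{k-i}\bigr)_{0\le i\le M,\ M<k\le4M},$$
whose $2n$ rows are indexed by $i$. By Lemma 7, its entries lie in $\mathcal O_K$, and their images under $\sigma$ have absolute value at most
$$B_\sigma=(C_0h_\sigma m^4)^{4M}.$$
Identify a row vector $(v_i)$ with the polynomial $V=\sum v_iw^i$. It lies in the left kernel of $\mathbf B$ exactly when the coefficients of $w^{M+1},\dots,w^{4M}$ in $Vf$ vanish. The same description holds modulo any $\mathfrak p\nmid m$.

*The rank over $K$ is $2n$.* Suppose that $V\neq0$ lies in the left kernel, and let $U$ be the part of $Vf$ of degree at most $M$. Then $\operatorname{ord}(Vf-U)>4M$, contrary to Lemma 8.

*The rank modulo each $\mathfrak p\in\mathcal P$ is at most $n$.* Write the function of Lemma 9 as $\rho=U_0/V_0$, where $U_0$ and $V_0$ have degree at most $n$. Since $m\ge12$,
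$$8M<16n\le64x/m^2<x/2<N\mathfrak p.$$
Lemma 9 therefore gives $V_0\bar f\equiv U_0\pmod{w^{4M+1}}$. For $0\le j\le n-1$, both $w^jV_0$ and $w^jU_0$ have degree at most $M$. So the polynomials $w^jV_0$ are $n$ linearly independent elements of the left kernel modulo $\mathfrak p$.

Lemma 5, with $\nu=2n$ and $\eta=1/2$, now gives
$$\sum_{\mathfrak p\in\mathcal P}\log N\mathfrak p\le2\sum_\sigma\bigl(\log(2n)+4M\log(C_0h_\sigma m^4)\bigr)\ll n\mathcal L.$$
This proves (2).

Apply (2) with $x,x/2,x/4,\dots$ and add. The primes not dividing $\Delta$ then contribute $O(x\mathcal L/m^2)$ to $\theta_E(x;m)$. The primes dividing $\Delta$ contribute at most $\log|N_{K/\mathbb Q}\Delta|\ll\mathcal L$, and by (F2) they contribute nothing unless $x/m^2\ge1/4$. This proves Theorem 2. $\square$

## 4. Proofs of Theorems 1 and 3

In this section implied constants may depend on $E$ and $K$. Separating the primes of norm at most $\sqrt x$ gives
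$$\pi_E(x;m)\le\frac{\theta_E(\sqrt x;m)}{\log2}+\frac{2\,\theta_E(x;m)}{\log x}.$$
By Theorem 2, and by Chebyshev's bound when $m=1$,
$$\pi_E(x;m)\ll\frac{\log2m}{m^2}\operatorname{Li}(x)\qquad(m\ge1,\ x\ge3).\tag{3}$$
For fixed $m$, (F1) and the Chebotarev density theorem give
$$\pi_E(x;m)/\operatorname{Li}(x)\longrightarrow1/n_m.\tag{4}$$
In particular $1/n_m\ll m^{-2}\log2m$. Summing (3) over $m>y$, we obtain, uniformly for $x\ge3$ and $y\ge2$,
$$\#\{\mathfrak p:N\mathfrak p\le x,\ d_{\mathfrak p}>y\}\le\sum_{m>y}\pi_E(x;m)\ll\frac{\log y}{y}\operatorname{Li}(x).\tag{5}$$

### Proof of Theorem 3(a)

We may assume $\varepsilon<1$. By Möbius inversion,
$$\frac1{\operatorname{Li}(x)}\sum_{N\mathfrak p\le x}\Phi(d_{\mathfrak p})=\sum_{m\ge1}\Phi^*(m)\,\frac{\pi_E(x;m)}{\operatorname{Li}(x)}.$$
The divisor bound gives $\Phi^*(m)\ll m^{1-\varepsilon/2}$. By (3), the $m$th term is $O(m^{-1-\varepsilon/2}\log2m)$ uniformly in $x$. The result follows from (4) by dominated convergence. $\square$

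### Proof of Theorem 1

Apply Theorem 3(a) with $\Phi(1)=1$ and $\Phi(n)=0$ for $n>1$. Then $\Phi^*=\mu$, and we obtain the asymptotic formula.

The positivity criterion over $\mathbb Q$ is due to Serre; see [CM] and the correction in [MS]. We include a short proof based on (5).

Suppose that $L=\mathbb Q(E[2])\ne\mathbb Q$. Let $P(y)$ be the product of the odd primes up to $y$, and let $Z_y=\mathbb Q(\mu_{P(y)})$. Fix $y_0\ge3$ such that $L\cap Z_y=L\cap Z_{y_0}$ for all $y\ge y_0$.

We claim that some element of $\operatorname{Gal}(LZ_{y_0}/\mathbb Q)$ is nontrivial on $L$ and on $\mathbb Q(\mu_\ell)$ for every prime $\ell\mid P(y_0)$.

- Suppose that $L\not\subset Z_{y_0}$. Complex conjugation on $Z_{y_0}$ has at least two extensions to $LZ_{y_0}$. They differ on $L$, so one of them works.
- Suppose that $L\subset Z_{y_0}$. Take a nontrivial character of $\operatorname{Gal}(L/\mathbb Q)$ and write it as a Dirichlet character $\chi=\prod_\ell\chi_\ell$ modulo $P(y_0)$. We need a unit $u$ with $\chi(u)\ne1$ and $u\not\equiv1\pmod\ell$ for each $\ell\mid P(y_0)$. If $\chi=\chi_3$, take $u=-1$. Otherwise $\chi_\ell$ is nontrivial for some $\ell\ge5$. It then takes at least two values on $\mathbb F_\ell^\times\setminus\{1\}$. Take $u\equiv-1$ at the other primes, and choose $u\bmod\ell$ in this set so that $\chi(u)\ne1$.

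This proves the claim.

For $y\ge y_0$, the choice of $y_0$ makes $LZ_{y_0}$ and $\mathbb Q(\mu_{P(y)/P(y_0)})$ linearly disjoint. Consider the primes $p$ that do not split completely in $L$ and satisfy $p\not\equiv1\pmod\ell$ for every odd prime $\ell\le y$. By Chebotarev's theorem, their density is at least
$$\frac1{[LZ_{y_0}:\mathbb Q]}\prod_{y_0<\ell\le y}\Bigl(1-\frac1{\ell-1}\Bigr)\gg\frac1{\log y}.$$
The Weil pairing gives $d_p\mid p-1$. So each such $p$ has $d_p=1$ or $d_p>y$. By (5), there are constants $c,C>0$ such that
$$\delta_E\ge\frac{c}{\log y}-\frac{C\log y}{y}.$$
The right side is positive for large $y$. $\square$

### Proof of Theorem 3(b)–(e)

**(b)** By (5), the primes with $d_{\mathfrak p}>\psi(N\mathfrak p)/2$ have density zero. For large $N\mathfrak p$ we have $d_{\mathfrak p}e_{\mathfrak p}=\#E(k_{\mathfrak p})\ge N\mathfrak p/2$.

**(c)** Part (a), with $\Phi(n)=1/n$, gives $\sum_{N\mathfrak p\le x}1/d_{\mathfrak p}=(c_E+o(1))\operatorname{Li}(x)$ for some constant $c_E$. This constant is positive by (5). Hasse's bound gives $e_{\mathfrak p}=N\mathfrak p/d_{\mathfrak p}+O(\sqrt{N\mathfrak p})$. By partial summation,
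$$\sum_{N\mathfrak p\le x}e_{\mathfrak p}\sim c_E\frac{x^2}{2\log x}\sim c_E\operatorname{Li}(x^2).$$

**(d)** By (F2) and (3),
$$\sum_{N\mathfrak p\le x}d_{\mathfrak p}=\sum_{m\le2\sqrt x}\varphi(m)\pi_E(x;m)\ll\operatorname{Li}(x)\sum_{m\le2\sqrt x}\frac{\log2m}{m}\ll x\log x.$$

**(e)** We use the effective prime ideal theorem in the following form. If $\zeta_L$ has no zeros in $\operatorname{Re}s>\Theta$, then the number of prime ideals of $L$ of norm at most $x$ is
$$\operatorname{Li}(x)+O\bigl(x^\Theta(\log|\operatorname{disc}L|+[L:\mathbb Q]\log x)\bigr).$$
This is the standard consequence of the explicit formula in [LO].

For $L=K_m$ we have $\log|\operatorname{disc}L|\ll n_m\log2m$ by [Se2, Proposition 5], since $n_m\le m^4$ and $K_m/K$ is unramified outside $m\Delta$. At most $[L:\mathbb Q]\sqrt x$ of the prime ideals counted have residue degree greater than one over $K$. At most $O(n_m\log 2m)$ divide $m\Delta$. Dividing by $n_m$ and using (F1), we get
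$$\pi_E(x;m)=\operatorname{Li}(x)/n_m+O(x^\Theta\log mx).$$
Now $C_E(x)=\sum_m\mu(m)\pi_E(x;m)$. Use the last estimate for $m\le y$. For $m>y$, use (5) and $1/n_m\ll m^{-2}\log2m$. For $2\le y\le x$ this gives
$$C_E(x)-\delta_E\operatorname{Li}(x)\ll y\,x^\Theta\log x+x/y.$$
Take $y=x^{(1-\Theta)/2}(\log x)^{-1/2}$. $\square$

## 5. Proof of Theorem 4

We repeat the argument of Section 3 along a fixed curve in $A$. Constants in this section depend on $A/K$ and on the choices below, but never on $m$, $M$ or $x$.

### 5.1. Setup

Choose a symmetric very ample line bundle $\mathscr L$ on $A$, and a basis $s_0,\dots,s_r$ of its sections with $s_0(0)\ne0$ and $s_i(0)=0$ for $i\ge1$. The functions $\xi_i=s_i/s_0$ generate the coordinate ring of an affine neighbourhood of $0$. Order them so that $\xi_1,\dots,\xi_g$ are local parameters at $0$. We use these as coordinates on the formal group.

Choose a smooth projective geometrically connected curve $C/K$, a point $o\in C(K)$, and a nonconstant morphism $\gamma:C\to A$ with $\gamma(o)=0$. For instance, normalize the component through $0$ of the locus $\xi_2=\dots=\xi_g=0$. Put $\delta=\deg\gamma^*\mathscr L>0$.

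The degree of a function on $C$ means the degree of its divisor of poles. Let $z\in K(C)$ be a local parameter at $o$, and put $e=\deg z$. Let $y_1,\dots,y_e$ be a basis of $K(C)$ over $K(z)$ consisting of functions regular at $o$. Put $\kappa_0=\sum_j\deg y_j$. For $M\ge1$ let
$$W_M=\operatorname{span}_K\{z^ly_j:\ 0\le l<M,\ 1\le j\le e\}.$$
This space has dimension $eM$. The poles of its elements are bounded by the divisor $M(z)_\infty+\sum_j(y_j)_\infty$, which has degree $eM+\kappa_0$.

Using division by $m$ in the formal group, define
$$\gamma_m=[m]^{-1}\circ\gamma,\qquad f_i=\xi_i\circ\gamma_m\in zK[[z]]\quad(1\le i\le r).$$
Let $\omega_1,\dots,\omega_g$ be a basis of the invariant differentials. Write $d\xi_i=\sum_jP_{ij}(\xi_1,\dots,\xi_r)\,\omega_j$ with polynomials $P_{ij}$. Write $\gamma^*\omega_j=u_j\,dz$, where $u_j\in K(C)$ is regular at $o$. Since $[m]^*\omega_j=m\omega_j$, we have
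$$m\,\frac{df_i}{dz}=\sum_jP_{ij}(f_1,\dots,f_r)\,u_j,\qquad f_i(0)=0.\tag{6}$$
This system determines the coefficients of the $f_i$ recursively, so its formal solution is unique.

### 5.2. Three lemmas

**Lemma 10.** *There is a positive integer $\kappa$ with the following property. If $m^2>\delta$ and $M\ge1$, then there is an index $i$ such that*
$$\operatorname{ord}_z(Vf_i-U)<\kappa M\quad\text{for all }(U,V)\in W_M^2\setminus\{(0,0)\}.$$

*Proof.* Put $\kappa_1=e+\kappa_0$, and let $\kappa>\kappa_1$. A nonzero element of $W_M$ vanishes at $o$ to order at most $\kappa_1M$.

Suppose that for every $i$ some pair $(U_i,V_i)\neq(0,0)$ violates the inequality. Then $V_i\ne0$. The function $\rho_i=U_i/V_i$ has degree at most $\kappa_1M$, and
$$\rho_i\equiv f_i\pmod{z^{(\kappa-\kappa_1)M}}.$$
Degrees are subadditive under sums and products, and $\deg(d\rho/dz)\le2\deg\rho+O(1)$. Hence the function
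$$m\,\frac{d\rho_i}{dz}-\sum_jP_{ij}(\rho_1,\dots,\rho_r)\,u_j$$
has degree at most $\kappa_2M$, for a constant $\kappa_2$ independent of $\kappa$. By (6), it vanishes at $o$ to order at least $(\kappa-\kappa_1)M-1$. If $\kappa\ge\kappa_1+\kappa_2+2$, it is therefore zero.

Uniqueness in (6) now gives $f_i=\rho_i$ for all $i$. So $\gamma_m$ is the germ of a morphism $\gamma':C\to A$ with $m\gamma'=\gamma$. Then $\delta=m^2\deg\gamma'^*\mathscr L$, which contradicts $0<\delta<m^2$. $\square$

**Lemma 11.** *There are an integer $D\ge1$ and a constant $c$ such that the series $f_i(Dm^2z)$ and $Dy_j(Dm^2z)$ lie in $\mathcal O_K[[z]]$, and every conjugate of their $k$th coefficients has absolute value at most $(cm^2)^{k+1}$.*

*Proof.* Consider the formal group law, the expansions of the $\xi_i$ in $\xi_1,\dots,\xi_g$, and the expansions of $\xi_i\circ\gamma$ and $y_j$ in $z$. These are finitely many algebraic power series. By Eisenstein's theorem, their coefficients are $S$-integers for some finite set of places $S$ containing the archimedean ones, and they converge near $0$ in every completion of $K$.

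The formal map $\Psi(T)=m^{-2}[m](mT)=T+\cdots$ has $S$-integral coefficients, so its inverse does too. Since
$$\gamma_m(m^2z)=m\,\Psi^{-1}\bigl(m^{-2}\gamma(m^2z)\bigr)$$
in formal coordinates, the series $f_i(m^2z)$ has $S$-integral coefficients.

Let $v\in S$. The logarithm and exponential of the formal group converge near $0$ over $K_v$, because $A(K_v)$ is a commutative $K_v$-analytic Lie group. Therefore
$$\xi_i\bigl(\exp(\tau\log\gamma(z))\bigr)=\sum_{k\ge1}\sum_{l=1}^k a_{ikl}\,\tau^lz^k$$
converges near $(\tau,z)=(0,0)$. Its coefficients do not depend on $m$ and satisfy $|a_{ikl}|_v\le R^k$ for some constant $R$. Setting $\tau=1/m$ gives $f_i$.

Thus the $k$th coefficient of $f_i(m^2z)$ has absolute value at most $R^k$ at finite $v\in S$, and at most $kR^km^{2k}$ at archimedean $v$. After enlarging $R$, the $k$th coefficient of $y_j$ is at most $R^{k+1}$ at each $v\in S$. Take $D$ divisible by a sufficiently high power of each finite prime in $S$. $\square$

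Replace each $y_j$ by $Dy_j$; this does not change $W_M$. Fix a finite set of primes $\Sigma$, independent of $m$, outside which all the fixed data have good reduction. Thus for $\mathfrak p\notin\Sigma$:

- $A$, $\mathscr L$, the $s_i$, $C$, $o$, $\gamma$, $z$ and the $y_j$ reduce to objects of the same kind, with the same degrees;
- $\bar s_0(0)\neq0$, and the chosen local parameters remain local parameters;
- the power series expansions of these data commute with reduction.

If also $\mathfrak p\nmid m$, then $[m]$ is invertible on the formal group over the local ring at $\mathfrak p$. So the formation of $f_i$ commutes with reduction as well.

**Lemma 12.** *Let $\mathfrak p\notin\Sigma$ and $m\mid d_{\mathfrak p}$, and put $q=N\mathfrak p$. For each $i$ there is a function $\rho$ on $\bar C$, regular at $\bar o$, such that*
$$\deg\rho\le4\delta q/m^2\qquad\text{and}\qquad\bar f_i\equiv\rho\pmod{z^q}.$$

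*Proof.* Write $1-\mathrm{Fr}=m\beta$ and put $\rho=\bar\xi_i\circ\beta\circ\bar\gamma$. The formal coordinates of $\mathrm{Fr}\circ\bar\gamma$ are divisible by $z^q$. Hence $[m]\circ\beta\circ\bar\gamma\equiv\bar\gamma\pmod{z^q}$. Applying $[m]^{-1}$ and then $\bar\xi_i$ gives the congruence.

For a morphism $\phi:\bar C\to\bar A$, put $Q(\phi)=\deg\phi^*\bar{\mathscr L}\ge0$. Since $\mathscr L$ is symmetric, $Q$ is a quadratic form, by the theorem of the cube. We have $Q(\bar\gamma)=\delta$ and $Q(\mathrm{Fr}\circ\bar\gamma)=q\delta$. The parallelogram law gives
$$m^2Q(\beta\circ\bar\gamma)=Q(\bar\gamma-\mathrm{Fr}\circ\bar\gamma)\le2(1+q)\delta\le4q\delta.$$
Finally, $\rho$ is a quotient of two sections of $(\beta\circ\bar\gamma)^*\bar{\mathscr L}$, so $\deg\rho\le Q(\beta\circ\bar\gamma)$. $\square$

### 5.3. Conclusion

As in §3.4, bounded values of $m$ and the primes in $\Sigma$ can be absorbed into the implied constant. By dyadic summation, it suffices to prove for large $m$ that
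$$\sum_{\mathfrak p\in\mathcal P}\log N\mathfrak p\ll\frac{x\log m}{m^2},\qquad\mathcal P=\{\mathfrak p\notin\Sigma:\ x/2<N\mathfrak p\le x,\ m\mid d_{\mathfrak p}\}.$$
By (F2) we may assume $m^2\le4x$. Put
$$M=\bigl\lceil2(\kappa_0+1+4\delta x/m^2)\bigr\rceil,$$
so that $M\ll x/m^2$. For $m$ larger than a constant, we have $m^2>\delta$ and $\kappa M\le x/2$.

Take the index $i$ supplied by Lemma 10. Consider the $\nu=2eM$ series
$$z^ly_j,\qquad z^ly_jf_i\qquad(0\le l<M,\ 1\le j\le e).$$
Form the matrix whose rows list their coefficients of $z^k$ for $0\le k<\kappa M$. Multiply column $k$ by $(Dm^2)^k$, and call the result $\mathbf B$.

By Lemma 10, $\mathbf B$ has rank $\nu$. By Lemma 11, its entries lie in $\mathcal O_K$, and all their conjugates have absolute value at most $\exp(O(M\log m))$.

Let $\mathfrak p\in\mathcal P$. Since $\kappa M<N\mathfrak p$, we may replace $\bar f_i$ by the function $\rho$ of Lemma 12 when computing $\mathbf B$ modulo $\mathfrak p$. All the functions $\bar z^l\bar y_j$ and $\bar z^l\bar y_j\rho$ have poles bounded by the single effective divisor
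$$M(\bar z)_\infty+\sum_j(\bar y_j)_\infty+(\rho)_\infty.$$
So they span a space of dimension at most
$$eM+\kappa_0+4\delta x/m^2+1\le eM+M/2\le3\nu/4.$$
Thus $\mathbf B$ has rank at most $3\nu/4$ modulo $\mathfrak p$. Lemma 5, with $\eta=1/4$, gives
$$\sum_{\mathfrak p\in\mathcal P}\log N\mathfrak p\ll M\log m\ll\frac{x\log m}{m^2}.$$

This proves the first assertion of Theorem 4. The deductions of (3), (4) and Theorem 3(a) used only this bound, Chebyshev's bound, (F1) and Chebotarev's theorem, so they apply to $A$. Finally, $A(k_{\mathfrak p})$ can be generated by $2g-1$ elements exactly when $d_{\mathfrak p}=1$. $\square$

## References

[AG] A. Akbary and D. Ghioca, *A geometric variation of Titchmarsh divisor problem*, Int. J. Number Theory 8 (2012).

[BMP] I. Borosh, C. J. Moreno and H. Porta, *Elliptic curves over finite fields II*, Math. Comp. 29 (1975).

[Bo] J.-B. Bost, *Algebraic leaves of algebraic foliations over number fields*, Publ. Math. IHÉS 93 (2001).

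[BS] W. D. Banks and I. E. Shparlinski, *Sato–Tate, cyclicity, and divisibility statistics on average for elliptic curves of small height*, Israel J. Math. 173 (2009).

[CC] D. V. Chudnovsky and G. V. Chudnovsky, *Padé approximations and Diophantine geometry*, Proc. Natl. Acad. Sci. USA 82 (1985).

[CM] A. C. Cojocaru and M. R. Murty, *Cyclicity of elliptic curves modulo $p$ and elliptic curve analogues of Linnik's problem*, Math. Ann. 330 (2004).

[Co] A. C. Cojocaru, *On the cyclicity of the group of $\mathbb F_p$-rational points of non-CM elliptic curves*, J. Number Theory 96 (2002).

[CS] F. Campagna and P. Stevenhagen, *Cyclic reduction densities for elliptic curves*, arXiv:2001.00028.

[CT] Cureton and Thorner, *Report: A quasi-Riemann hypothesis for Dedekind zeta functions*, Axiom Math preprint, hexagon:2610.00200 (2026), as cited in [Li].

[Du] W. Duke, *Almost all reductions modulo $p$ of an elliptic curve have a large exponent*, C. R. Math. Acad. Sci. Paris 337 (2003).

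[Er] P. Erdős, *Über die Primzahlen gewisser arithmetischer Reihen*, Math. Z. 39 (1935).

[FK] T. Freiberg and P. Kurlberg, *On the average exponent of elliptic curves modulo $p$*, arXiv:1203.4382.

[FM] A. T. Felix and M. R. Murty, *On the asymptotics for invariants of elliptic curves modulo $p$*, J. Ramanujan Math. Soc. 28 (2013).

[FP] T. Freiberg and P. Pollack, *The average of the first invariant factor for reductions of CM elliptic curves mod $p$*, arXiv:1410.7212.

[GM] R. Gupta and M. R. Murty, *Cyclicity and generation of points mod $p$ on elliptic curves*, Invent. Math. 101 (1990).

[HT] F. Hess and L. Tomczak, *Artin's conjecture for abelian varieties with Frobenius condition*, arXiv:2212.03386.

[JSV] P. N. Jha, A. Saha and A. Vatwani, *Cyclicity of Drinfeld modules modulo primes in arithmetic progressions*, arXiv:2611.03607.

[Kob] N. Koblitz, *Primality of the number of points on an elliptic curve over a finite field*, Pacific J. Math. 131 (1988).

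[Kol] E. R. Kolchin, *Rational approximation to solutions of algebraic differential equations*, Proc. Amer. Math. Soc. 10 (1959).

[Kow] E. Kowalski, *Analytic problems for elliptic curves*, arXiv:math/0510197.

[Li] B. Liu, *Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis*, arXiv:2610.26835.

[LO] J. C. Lagarias and A. M. Odlyzko, *Effective versions of the Chebotarev density theorem*, in *Algebraic Number Fields*, Academic Press, 1977.

[LT] S. Lang and H. Trotter, *Primitive points on elliptic curves*, Bull. Amer. Math. Soc. 83 (1977).

[Ma] K. Mahler, *On a theorem of Liouville in fields of positive characteristic*, Canad. J. Math. 1 (1949).

[MS] A. Milner and J. Shotton, *The smallest invariant factor of elliptic curves, and coincidences*, arXiv:2604.21601.

[Mu] M. R. Murty, *On Artin's conjecture*, J. Number Theory 16 (1983).

[Mum] D. Mumford, *Abelian Varieties*, Oxford University Press, 1970.

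[OA] OpenAI, *The Quasi-Riemann Hypothesis: A Zero-Free Half-Plane $\operatorname{Re}s>7/8$*, preprint (2026).

[Se1] J.-P. Serre, *Résumé des cours de 1977–1978*, Annuaire du Collège de France (1978).

[Se2] J.-P. Serre, *Quelques applications du théorème de densité de Chebotarev*, Publ. Math. IHÉS 54 (1981).

[Si] J. H. Silverman, *The Arithmetic of Elliptic Curves*, 2nd ed., Springer, 2009.

[SS] J. H. Silverman and K. E. Stange, *Amicable pairs and aliquot cycles for elliptic curves*, Exp. Math. 20 (2011).
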